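\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[margin=2.2cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\Ha}{\operatorname{Ha}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Nm}{\operatorname{N}}

{\theoremstyle{definition}\newtheorem{defi}{Definition}[section]}
{\theoremstyle{remark}\newtheorem{nota}[defi]{Remark}}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
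\newtheorem{lema}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}

\begin{document}

\title{Dwork families and ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth projective variety over a number field is expected to have ordinary reduction at a positive proportion of the primes. We prove this, in the sense of upper Dirichlet density, for all but $(\log H)^{O(1)}$ of the members of height at most $H$ of a Dwork family. It is a case of a theorem on arbitrary smooth projective families. In particular, $100\%$ of the hyperelliptic Jacobians of any dimension over $\QQ$, and of the smooth hypersurfaces of any degree and dimension, are ordinary at a set of primes of upper density at least $1-\eps$. The proof combines the irreducibility of certain Gauss-Manin $\cD$-modules with a version of Stepanov's method that uses many primes at once.
\end{abstract}

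\maketitle

\section{Introduction}

Let $K$ be a number field of degree $D$, with ring of integers $\cO$. Take an integer $n\geq2$ and coprime positive integers $w_0,\ldots,w_n$ with sum $d$. The associated Dwork family is
$$\cX_{n,w}:\quad x_0^d+\ldots+x_n^d-\lambda x_0^{w_0}\cdots x_n^{w_n}=0\subset\PP^n\times\AA^1 .$$
We fix a value $t\in K$ of the parameter and ask for which primes of $K$ the fibre over $t$ has ordinary reduction. We will answer for almost every $t$, by a method that applies to any family of smooth projective varieties.

\subsection{Some history}

Dwork used these families to study the variation of the zeta function with $\lambda$, the prime being fixed. That variation is governed by the Gauss-Manin connection. Its invariant part under a natural group of automorphisms is hypergeometric up to constant factors, as shown by Katz \cite{KaAnother} and, algebraically, by Casta\~no Dom\'inguez \cite{CD}. For the unit root in the classical case $w=(1,\ldots,1)$, see \cite{Yu}.

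Much less is known when the variety is fixed and the prime moves. A conjecture attributed to Serre predicts that an abelian variety over $K$ has a positive density of ordinary primes, and the same is expected of every smooth projective variety. Even the existence of infinitely many primes at which Frobenius is bijective on the cohomology of the structure sheaf is open. This is the weak ordinarity conjecture of Musta\c{t}\u{a} and Srinivas \cite{MS}, who showed that it controls the comparison of multiplier and test ideals.

Serre's conjecture holds for elliptic curves and abelian surfaces \cite{Og,Sa}, and its analogue holds for K3 surfaces \cite{BZ}. In higher dimension the known cases have extra endomorphisms or a small Mumford-Tate group \cite{Pi,Fi,CLMPT}. These proofs use the Weil bounds to show that a Frobenius trace divisible by $p$ has few possible values. That argument is not available for a general abelian threefold or for a quintic threefold. Very recently, Wang, Yi and Zhang \cite{WYZ} obtained a positive proportion of ordinary primes for Ramanujan's $\Delta$ by a determinant method based on its $q$-expansion.

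In many families the generic fibre modulo $p$ is known to be ordinary \cite{IlOrd,GP}. This does not settle the question for any fibre over $K$, since almost all primes are large compared with the height of a given point. We know of no published result giving infinitely many ordinary primes for a positive proportion of the Dwork quintics, or of the hyperelliptic curves of genus three over $\QQ$.

\subsection{Some notions on ordinarity}

Let $V$ be a smooth projective variety over a perfect field of characteristic $p$ whose Hodge-de Rham spectral sequence degenerates. The space $H^i_{\rm dR}(V)$ carries the decreasing Hodge filtration $F^\bullet$ and the increasing conjugate filtration $G_\bullet$. The Cartier operator identifies $G_a/G_{a-1}$ with the Frobenius twist of $F^a/F^{a+1}$. We say that $V$ is \emph{$(i,a)$-ordinary} if
$$H^i_{\rm dR}(V)=F^a\oplus G_{a-1}.$$
For $a=1$ this means that Frobenius is bijective on $H^i(V,\cO_V)$. The cokernel of $\Omega^{\geq a}\oplus\tau_{\leq a-1}\Omega^\bullet\to\Omega^\bullet$ is a shift of the sheaf of exact $a$-forms. Hence $V$ is ordinary in the sense of Bloch and Kato if and only if it is $(i,a)$-ordinary for all $(i,a)$. When crystalline cohomology is torsion free, this is the equality of the Newton and Hodge polygons \cite[\S7]{BK}.

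\begin{defi}
Let $f:\cX\to B$ be a smooth projective morphism, where $B$ is a smooth, geometrically irreducible, quasi-projective variety over $K$ of positive dimension. A prime $\pp$ of $K$ is a \emph{jump prime} of $t\in B(K)$ if, for some $(i,a)$, the geometric generic fibre of $f$ modulo $\pp$ is $(i,a)$-ordinary but $\cX_t$ modulo $\pp$ is not.
\end{defi}

The set of jump primes of $t$ is well defined up to finitely many elements. Densities will always be Dirichlet densities. Thus the upper and lower densities of a set $\Sigma$ of primes are the upper and lower limits of $\sum_{\pp\in\Sigma}\Nm\pp^{-\sigma}/\log\frac1{\sigma-1}$ as $\sigma\to1^+$. Upper natural density is at least upper Dirichlet density. We fix an embedding of $B$ in a projective space, write $h(t)$ for the absolute logarithmic Weil height, and call $e^{h(t)}$ the height of $t$.

\subsection{Contents of the paper}

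Here is our result on Dwork families.

\begin{teo}\label{dwork}
There is a constant $C=C(w,K)$ such that the following holds for all $0<\eps<1$ and $H\geq3$.
\begin{enumerate}[i)]
\item For all but at most $(C\eps^{-1}\log H)^C$ of the $t\in K$ of height at most $H$, the fibre of $\cX_{n,w}$ over $t$ has ordinary reduction at a set of primes of upper density at least $(1-\eps)/[K(\mu_d):K]$.
\item Let $w=(1,\ldots,1)$. For all but at most $C\eps^{-2n-3}(\log H)^{n+1}$ of those $t$, the Hasse invariant of the fibre is nonzero (that is, its middle cohomology has a unit root) at a set of primes of upper density at least $1-\eps$.
\end{enumerate}
\end{teo}

It will follow from our main theorem, which makes no assumption on the monodromy or on the Hodge numbers.

\begin{teo}\label{main}
For every $f:\cX\to B$ as above there is a constant $C$ with the following property. For all $0<\eps<1$ and $H\geq3$, the points $t\in B(K)$ of height at most $H$ whose jump primes have lower density greater than $\eps$ lie on a hypersurface, not containing $B$, of degree at most
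$$(C\eps^{-1}\log H)^C.$$
In particular, if $B$ is a curve, the number of such points satisfies a bound of the same form.
\end{teo}

\begin{coro}\label{hundred}
Let $B$ be open in $\AA^s_\QQ$, and suppose that the generic fibre of $f$ modulo $p$ is ordinary for almost all $p$. Then, with at most $(C\eps^{-1}\log H)^CH^{s-1}$ exceptions, the fibres over the points of $B\cap\ZZ^s\cap[-H,H]^s$ have ordinary reduction at a set of primes of upper density at least $1-\eps$. This applies to smooth complete intersections of any dimension and multidegree, and to the hyperelliptic curves of any genus and their Jacobians.
\end{coro}

Let us describe the proof. The Hasse invariant modulo $p$ is the value, on the Hodge line, of a horizontal linear form of degree $O(p)$ in $\lambda$. We construct a single polynomial $P(\lambda,z,Y)$ with integer coefficients such that, for all primes of size about $X$, the reduction of $P(\lambda,\lambda^p,Y)$ is divisible by that form. If $t$ has many jump primes, the derivatives of $P$ at $t$ along the connection are divisible by all of them, and so they vanish. A zero estimate shows that this can happen at few points. The bound does not depend on $X$, so we can let $X$ tend to infinity.

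Treating $\lambda^p$ as a constant is Stepanov's idea \cite{Ste}. It was applied to solutions of differential equations modulo a fixed prime in \cite{HB,GW}. Pooling the congruences of many primes is the principle of the larger sieve \cite{Ga}. The zero estimate is of Shidlovskii's type \cite{Sh}, and the height estimates come from the theory of $G$-functions \cite{An}.

Section \ref{gm} collects what we need on Gauss-Manin systems in characteristic zero. In section \ref{hasse} we reduce them modulo primes and state a version of Theorem \ref{main} for a single range of primes. The auxiliary polynomial is built in section \ref{aux}. Section \ref{zero} contains the zero estimate and the end of the proofs.

\section{Gauss-Manin systems}\label{gm}

Until the proof of Theorem \ref{main} we assume that $B=\{\Delta\neq0\}\subset\AA^s_K$, with coordinates $\lambda=(\lambda_1,\ldots,\lambda_s)$ and $\Delta\in\cO[\lambda]$. We may shrink $B$, as this only discards a fixed hypersurface. So we can choose an integer $\nu$ such that $f$ extends to a smooth projective morphism over $\Spec\cO[\nu^{-1}][\lambda,\Delta^{-1}]$ with free Hodge and de Rham cohomology sheaves and degenerate Hodge-de Rham spectral sequence. We also ask that the primes not dividing $\nu$ be unramified and do not divide $\Delta$.

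Fix a pair $(i,a)$. Let $\cH$ be the $i$-th de Rham cohomology bundle, let $q$ be the rank of $F^a\cH$, assumed positive, and put
$$E=\textstyle\bigwedge^q\cH .$$
The smallest nonzero step of the Hodge filtration of $E$ is the line $\bigwedge^qF^a\cH$. Choose a basis $e_1,\ldots,e_r$ of $E$ such that $e_1$ generates this line. After replacing $\Delta$ by a power of $\nu\Delta$, the coordinates $y$ of a flat section satisfy
$$\dd_by=\Delta^{-1}A_by,\qquad A_b\in M_r(\cO[\lambda]),\quad b=1,\ldots,s.$$
For $t\in B(K)$ we denote by $y_t\in K[[\lambda-t]]^r$ the solution with $y_t(t)=e_1$.

Let $Y_1,\ldots,Y_r$ be the dual basis. The connection gives commuting derivations $\nabla_1,\ldots,\nabla_s$ of $K(\lambda)[Y]$. They preserve the degree in $Y$ and the subring $\cO[\lambda,\Delta^{-1}][Y]$, and for every solution $y$ and multi-index $\alpha$,
\begin{equation}\label{chain}
\dd^\alpha\big(Q(\lambda,y(\lambda))\big)=(\nabla^\alpha Q)(\lambda,y(\lambda)).
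\end{equation}

\begin{defi}
Let $I_m$ be the set of forms $Q\in K(\lambda)[Y]$ of degree $m$ in $Y$ such that $(\nabla^\alpha Q)(\lambda,e_1)=0$ for every $\alpha$. We put
$$\cM_m=K(\lambda)[Y]_m/I_m,\qquad N_m=\dim_{K(\lambda)}\cM_m,\qquad\rho=N_1.$$
\end{defi}

By Leibniz's rule, $I=\bigoplus I_m$ is an ideal stable under the $\nabla_b$. Let $\sigma$ be the linear functional $Q\mapsto Q(\lambda,e_1)$, and let $\sigma_\alpha$ be its derivatives for the dual connection. The same rule shows that $I_m=\bigcap_\alpha\ker\sigma_\alpha$. So $\cM_m$ is dual to the $\cD$-submodule of $E^{\otimes m}$ generated by $e_1^{\otimes m}$ over $K(\lambda)$. Note also that, by (\ref{chain}), an element of $I$ with polynomial coefficients vanishes on $(\lambda,y_t(\lambda))$ for every $t\in B(K)$.

\begin{prop}[Irreducibility]\label{irr}
For every $m$, the module $\cM_m$ is irreducible over $\CC(\lambda)$.
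\end{prop}
\begin{proof}
By \cite[Prop. 1.13]{De}, the polarizable variation of Hodge structure $E^{\otimes m}$ is a direct sum $\bigoplus_j S_j\otimes W_j$ of complex variations. Here the $S_j$ are irreducible as local systems and the $W_j$ are constant. The smallest nonzero step of the Hodge filtration is the line generated by $e_1^{\otimes m}$. Having rank one, it lies in $S_j\otimes v$ for one index $j$ and one vector $v\in W_j$. The submodule generated by $e_1^{\otimes m}$ is then contained in the flat bundle of $S_j\otimes v$. Thus its local system is irreducible, and the same follows for the submodule and its dual.
\end{proof}

\begin{lema}[Ranks]\label{ranks}
The space $\cM_m$ has a basis of monomials in $Y$ that contains $Y_1^m$. For $m\geq1$,
$$N_m\leq(m+1)^{\rho-1}\qquad\text{and}\qquad N_{m-1}\geq(1-\rho/m)N_m .$$
\end{lema}
\begin{proof}
Take a lexicographic order in which $Y_1$ is the smallest variable. The monomials outside the initial ideal of $I$ form a basis of the quotient, and this basis is closed under taking divisors. It contains $Y_1^m$, which is the smallest monomial of degree $m$ and is not in $I$. Its members involve only $\rho$ variables, which gives the first inequality.

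For the second, write each basis monomial $M$ of degree $m$ as $Y_\gamma M'$ in all possible ways, and give each factorization the weight $\deg_{Y_\gamma}M=\deg_{Y_\gamma}M'+1$. Every $M$ has total weight $m$, and every $M'$ has total weight at most $m-1+\rho$. Hence $mN_m\leq(m-1+\rho)N_{m-1}$.
\end{proof}

The next statement is a form of the well-known fact that Gauss-Manin connections are $G$-connections \cite{An}. We include the argument because we need the dependence on $t$.

\begin{prop}[Heights]\label{heights}
There is a constant $c\geq1$ such that, if $h\geq1$, $t\in B(K)$ and $h(t)\leq h$, then the affine point formed by all the Taylor coefficients of $y_t$ of order at most $j$ has logarithmic height at most $chj$.
\end{prop}
\begin{proof}
We have $\dd^\alpha y=\Delta^{-|\alpha|}A^{(\alpha)}y$, where $A^{(0)}$ is the identity and raising $\alpha_b$ by one replaces $A^{(\alpha)}$ by
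$$\Delta\,\dd_bA^{(\alpha)}-|\alpha|(\dd_b\Delta)A^{(\alpha)}+A^{(\alpha)}A_b .$$
So $A^{(\alpha)}$ has entries in $\cO[\lambda]$ of degree $O(|\alpha|)$. At each archimedean place, the absolute values of the coefficients of $A^{(\alpha)}/\alpha!$ add up to at most $e^{O(|\alpha|)}$.

Let $\pp\nmid\nu$ lie over $p$. The $\pp$-adic completion of $E$ is an $F$-crystal, so its solutions at the generic point converge on the open unit polydisc \cite[Prop. 3.1]{KaTD}. In this situation the theorem of Dwork and Robba \cite[Ch. IV, \S3]{DGS} bounds the Gauss norm of $A^{(\alpha)}/\alpha!$ by $p^{(r-1)\lfloor\log_p|\alpha|\rfloor}$ when $\alpha$ has a single nonzero entry. Divided derivatives of rational functions do not increase the Gauss norm. Differentiating with respect to one variable at a time, we get the bound $p^{s(r-1)\lfloor\log_p|\alpha|\rfloor}$ for every $\alpha\neq0$. For $p\mid\nu$ we simply use $v_p(\alpha!)\leq|\alpha|$.

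It follows that $q_j=\nu^j\operatorname{lcm}(1,\ldots,j)^{s(r-1)}=e^{O(j)}$ is a common denominator of the $A^{(\alpha)}/\alpha!$ with $|\alpha|\leq j$. The point in the statement has homogeneous coordinates $q_j\Delta(t)^j$ and the entries of $q_j\Delta(t)^{j-|\alpha|}A^{(\alpha)}(t)e_1/\alpha!$. These are values at $t$ of polynomials with integral coefficients, of degree $O(j)$ and size $e^{O(j)}$, which proves the bound.
\end{proof}

\section{Hasse invariants}\label{hasse}

From now on $\pp$ denotes a prime of degree one not dividing $\nu$, with residue field $\FF_p$. The remaining primes have density zero.

Modulo $\pp$, the conjugate filtration of $\cH$ consists of horizontal subbundles, its graded pieces are the Frobenius pull-backs of the Hodge bundles, and its formation commutes with base change \cite[2.3.2]{Ka72}, \cite[\S\S3, 7]{Ka70}. So we have a horizontal surjection onto a line bundle,
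$$E\longrightarrow\textstyle\bigwedge^q(\cH/G_{a-1}).$$
Since $\FF_p[\lambda,\Delta^{-1}]$ is factorial, we can represent it by a linear form $u_\pp=\sum_\gamma u_\gamma(\lambda)Y_\gamma$ with coprime coefficients $u_\gamma\in\FF_p[\lambda]$. Horizontality means that
\begin{equation}\label{horizontal}
\nabla_bu_\pp\in\FF_p[\lambda,\Delta^{-1}]\,u_\pp\qquad(b=1,\ldots,s).
\end{equation}
The \emph{Hasse invariant} is $\Ha_\pp(\lambda)=u_\pp(\lambda,e_1)$. Up to a unit it is the determinant of $F^a\to\cH/G_{a-1}$, so it vanishes exactly at the fibres that are not $(i,a)$-ordinary.

\begin{prop}[Degrees]\label{degrees}
There is an integer $c_1$ such that, for almost all $\pp$, the $u_\gamma$ have degree at most $(c_1-1)p$ in each variable.
\end{prop}
\begin{proof}
Consider the variable $\lambda_1$, and view $f$ as a family over an open subset of the line over $K(\lambda_2,\ldots,\lambda_s)$. Apply semistable reduction \cite{KKMS}. After a finite extension of that field, we get a finite morphism $\pi:\Gamma\to\PP^1$ from a smooth projective geometrically connected curve, and a projective semistable family over $\Gamma$ extending the pull-back of $f$. Its logarithmic Hodge sheaves are locally free and its Hodge-de Rham spectral sequence degenerates \cite{St}. Let $\bar\cH$ be its $i$-th logarithmic de Rham cohomology bundle. Choose an effective divisor $\Gamma_0$ on $\Gamma$ such that $e_1,\ldots,e_r$ are sections of $(\bigwedge^q\bar\cH)(\Gamma_0)$.

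Spread out all these data and properties over an integral scheme of finite type dominating $\Spec\cO[\lambda_2,\ldots,\lambda_s]$. For almost all $\pp$, that scheme has a geometric point above the generic point of $\Spec\FF_p[\lambda_2,\ldots,\lambda_s]$. We work over this point.

By the logarithmic Cartier isomorphism \cite[\S1]{IlSS}, the $E_2$ terms of the conjugate spectral sequence are the Frobenius pull-backs of the logarithmic Hodge bundles. They are locally free, and the sequence degenerates over a dense open set, so it degenerates everywhere. Thus $G_{a-1}$ extends to a subbundle of $\bar\cH$ whose quotient has degree $p\deg F^a\bar\cH$. The images of $e_1,\ldots,e_r$ are then sections of a line bundle of degree $p\deg F^a\bar\cH+\deg\Gamma_0$. They define the composite of $\pi$ with the map $(u_1:\ldots:u_r):\PP^1\to\PP^{r-1}$. By Gauss's lemma, the degree of the latter map is $\max_\gamma\deg_{\lambda_1}u_\gamma$. This is $O(p)$, because $\deg F^a\bar\cH$ and $\deg\Gamma_0$ do not depend on $\pp$.
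\end{proof}

We now express multiplication by $u_\pp$ as a matrix. Fix $m\geq1$, and write $N=N_m$ and $N'=N_{m-1}$. Take monomial bases $M_1=Y_1^m,M_2,\ldots,M_N$ of $\cM_m$ and $M'_1,\ldots,M'_{N'}$ of $\cM_{m-1}$. Choose $\delta\neq0$ and $c_{\gamma jl}$ in $\cO[\lambda]$ such that
\begin{equation}\label{relations}
\delta Y_\gamma M'_j-\sum_lc_{\gamma jl}M_l\in I_m\qquad\text{for all }\gamma,j.
\end{equation}
Let $U_\pp$ be the $N\times N'$ matrix over $\FF_p[\lambda]$ whose entry $(l,j)$ is $\sum_\gamma u_\gamma c_{\gamma jl}$.

\begin{lema}\label{matrix}
Suppose that $p$ is large in terms of $m$ and that $\Ha_\pp\neq0$. Then:
\begin{enumerate}[i)]
\item $U_\pp$ is injective, and its entries have degree at most $c_1p$ in each variable.
\item If $(P_1,\ldots,P_N)\in U_\pp\FF_p[\lambda]^{N'}$, then $\big(\nabla^\alpha\sum_lP_lM_l\big)(\lambda,e_1)\in\Ha_\pp\cdot\,\FF_p[\lambda,\Delta^{-1}]$ for every $\alpha$.
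\end{enumerate}
\end{lema}
\begin{proof}
Define the ideal $\bar I\subset\FF_p(\lambda)[Y]$ by the same equations as $I$. It contains the reductions of the elements (\ref{relations}). So if $(P_l)=U_\pp(Q_j)$ and $Q=\sum_jQ_jM'_j$, then
$$\sum_lP_lM_l\equiv\delta u_\pp Q\pmod{\bar I}.$$
By (\ref{horizontal}), all the derivatives of $\delta u_\pp Q$ are multiples of $u_\pp$ in $\FF_p[\lambda,\Delta^{-1}][Y]$. Evaluating at $Y=e_1$ gives point ii.

If all the $P_l$ vanish, then $\delta u_\pp Q\in\bar I$. Since $\delta\Ha_\pp\neq0$, Leibniz's rule and induction on $|\alpha|$ give $(\nabla^\alpha Q)(\lambda,e_1)=0$ for all $\alpha$. Hence $\sigma_\alpha(Q)=0$ for all $\alpha$. In characteristic zero the matrix $(\sigma_\alpha(M'_j))_{\alpha,j}$ has a nonzero minor of order $N'$, and this minor stays nonzero modulo all large primes. So all the $Q_j$ vanish. The bound on the degrees follows from Proposition \ref{degrees}.
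\end{proof}

For $t\in B(K)$ and large $X$, put
$$\theta_t(X)=\frac1X\sum_\pp\log p,$$
where the sum runs over the $\pp$ such that $X<p\leq2X$, $\Ha_\pp\neq0$ and $\Ha_\pp(t)=0$. By the prime ideal theorem, the sum of $\log p$ over all $\pp$ in that range is at most $2X$ for large $X$. In particular $\theta_t(X)\leq2$. The core of the paper is the following statement.

\begin{teo}\label{scale}
There is a constant $C$ such that, for all $h\geq1$ and $0<\eta\leq1$, and for all $X$ large enough in terms of $h$ and $\eta$, the set
$$Z_X=\{t\in B(K)\,:\,h(t)\leq h,\ \theta_t(X)\geq\eta\}$$
lies on a hypersurface of $\AA^s$ of degree at most $C(h^s\eta^{-s-1})^{s+\rho}$.
\end{teo}

\section{The auxiliary polynomial}\label{aux}

Fix $h$ and $\eta$, and set
$$\kappa=\rho+sc_1,\qquad m=\left\lceil\frac{8D\kappa}{\eta}\Big(\frac{17sDh}{\eta}\Big)^s\right\rceil,\qquad k=\left\lfloor\frac{\eta X}{8sDh}\right\rfloor,\qquad T=\frac{\eta X}{3cDmh}.$$
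Note that $m$ does not depend on $X$, that $m\geq\kappa$, and that $k,T\leq X$. In this section and in the proof of Theorem \ref{scale}, $X$ is large, and implied constants may depend on $h$ and $\eta$ but not on $X$. There are finitely many $t\in B(K)$ with $h(t)\leq h$. So we may assume that all of them are integral, with $\Delta(t)$ a unit, at every prime of norm greater than $X$.

Introduce new variables $z=(z_1,\ldots,z_s)$, on which the $\nabla_b$ act as zero. We consider polynomials
\begin{equation}\label{shape}
P=\sum_{l=1}^NP_l(\lambda,z)M_l,\qquad P_l\in\ZZ[\lambda,z],\quad\deg_{\lambda_b}P_l<k,\quad\deg_{z_b}P_l<m .
\end{equation}
They form a free abelian group of rank $N(km)^s$. We write $\|P\|$ for the largest absolute value of a coefficient, and $\lambda^p$ for $(\lambda_1^p,\ldots,\lambda_s^p)$.

\begin{prop}\label{siegel}
There is a nonzero $P$ of the form (\ref{shape}), with $\log\|P\|\leq\eta X/(4D)$, such that
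\begin{equation}\label{congruence}
\big(P_l(\lambda,\lambda^p)\big)_{l}\bmod p\ \in\ U_\pp\FF_p[\lambda]^{N'}
\end{equation}
for every $\pp$ with $X<p\leq2X$ and $\Ha_\pp\neq0$.
\end{prop}
\begin{proof}
Since $k<p$, the vector in (\ref{congruence}) has degree less than $mp$ in each variable. Such vectors form an $\FF_p$-vector space of dimension $N(mp)^s$. By Lemma \ref{matrix}, $U_\pp$ maps the vectors of degree less than $(m-c_1)p$ in each variable injectively into that space. By Lemma \ref{ranks}, the image has codimension
$$N(mp)^s-N'\big((m-c_1)p\big)^s\leq N(mp)^s\Big(1-\Big(1-\frac\rho m\Big)\Big(1-\frac{sc_1}m\Big)\Big)\leq\frac\kappa mN(2mX)^s .$$
So the polynomials that satisfy all the conditions (\ref{congruence}) form a subgroup whose index has logarithm at most $2X\kappa N(2mX)^s/m$. By the pigeonhole principle, a subgroup of index $J$ in $\ZZ^L$ contains a nonzero vector with entries bounded by $J^{1/L}$. As $2X/k\leq17sDh/\eta$ for large $X$, we obtain $P\neq0$ with
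$$\log\|P\|\leq\frac{2X\kappa}m\Big(\frac{2X}k\Big)^s\leq\frac{\eta X}{4D}.\qedhere$$
\end{proof}

Fix such a $P$. For $t\in B(K)$ we define the power series
$$f_t(\lambda)=P(\lambda,t,y_t(\lambda))\in K[[\lambda-t]].$$

\begin{prop}\label{vanishing}
If $t\in Z_X$, then $\ord_tf_t\geq T$.
\end{prop}
\begin{proof}
Suppose that some Taylor coefficient $\xi=\dd^\alpha f_t(t)/\alpha!$ with $j=|\alpha|<T$ is nonzero. By (\ref{chain}),
$$\alpha!\,\xi=(\nabla^\alpha P)(t,t,e_1).$$

Let $\pp$ be one of the primes counted in $\theta_t(X)$. In characteristic $p$ the substitution $z=\lambda^p$ commutes with the $\nabla_b$. By (\ref{congruence}) and Lemma \ref{matrix}, the reduction of $(\nabla^\alpha P)(\lambda,\lambda^p,e_1)$ is therefore a multiple of $\Ha_\pp$ in $\FF_p[\lambda,\Delta^{-1}]$. Now $\Ha_\pp(t)=0$, and $t^p\equiv t$ modulo $\pp$ because $\pp$ has degree one. So $\alpha!\,\xi\equiv0$ modulo $\pp$. Since $j<p$, the integer $\alpha!$ is prime to $\pp$, and $\pp$ divides $\xi$. As $h(\xi)=h(\xi^{-1})$, we conclude that
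\begin{equation}\label{lower}
h(\xi)\geq\eta X/D .
\end{equation}

To bound $h(\xi)$ from above, expand (\ref{shape}) around $\lambda=t$. This writes $\xi$ as a sum of $X^{O(1)}$ terms. Each of them is the product of
\begin{itemize}
\item a coefficient of $P$,
\item a product of binomial coefficients, which is at most $2^{sk}$,
\item a monomial in $t$ of degree at most $s(k+m)$, and
\item $m$ Taylor coefficients of $y_t$ of order at most $j$.
\end{itemize}
Estimating $\xi$ at each place and using Proposition \ref{heights}, we get
$$h(\xi)\leq\log\|P\|+sk\log2+s(k+m)h+cmhj+O(\log X).$$
The first term is at most $\eta X/(4D)$. Each of $sk\log2$ and $skh$ is at most $\eta X/(8D)$, and $cmhj\leq\eta X/(3D)$. Hence $h(\xi)\leq5\eta X/(6D)+O(\log X)$, which contradicts (\ref{lower}) for large $X$.
\end{proof}

\section{Zero estimate and proof of the main results}\label{zero}

The series $f_t$ are built from different solutions and different values of $z$. We now show that a single polynomial in $\lambda$ controls their orders of vanishing.

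\begin{prop}\label{wronskian}
There are nonzero polynomials $\varphi,W\in\CC[\lambda]$, of total degrees at most $sm$ and $skm^sN+O(1)$, such that
$$\ord_tW\geq\ord_tf_t-m^sN$$
for every $t\in B(K)$ with $\varphi(t)\neq0$.
\end{prop}
\begin{proof}
Write $P=\sum_{e=1}^\mu\varphi_e(z)R_e(\lambda,Y)$ with $\mu$ minimal. Then $1\leq\mu\leq m^s$, and the $\varphi_e$ are nonzero and have degree less than $m$ in each variable. The $R_e$ are $\CC$-linearly independent combinations of the $M_l$, whose coefficients have degree less than $k$ in each variable. Put $\varphi=\varphi_1$.

Let $\cM$ be the extension of $\cM_m$ to $\CC(\lambda)$. It is irreducible by Proposition \ref{irr}, so its endomorphisms are the constants. We claim that $R=(R_1,\ldots,R_\mu)$ generates the semisimple module $\cM^\mu$. Otherwise some nonzero morphism $\cM^\mu\to\cM$ would kill $R$, and this would be a $\CC$-linear relation among the $R_e$.

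The spans of the $\nabla^\alpha R$ with $|\alpha|\leq j$ increase strictly with $j$ until they fill $\cM^\mu$. So there is a set $\mathcal A$ of $\mu N$ multi-indices, all with $|\alpha|<\mu N$, such that the $\nabla^\alpha R$ with $\alpha\in\mathcal A$ form a basis. Let $\delta_1\in K[\lambda]$ be a common denominator for the matrices of the $\nabla_b$ in the basis $(M_l)$. Then
$$\delta_1^{|\alpha|}\nabla^\alpha R_e\equiv\sum_lg_{\alpha,(e,l)}M_l\pmod I,$$
where the $g_{\alpha,(e,l)}$ are polynomials of total degree at most $sk+O(1)$. The determinant $W$ of the square matrix $(g_{\alpha,(e,l)})$, with $\alpha\in\mathcal A$, is nonzero and has the required degree.

Substitute $Y=y_t(\lambda)$, which annihilates $I$. By (\ref{chain}),
$$\delta_1^{|\alpha|}\,\dd^\alpha f_t=\sum_{e,l}g_{\alpha,(e,l)}\,\varphi_e(t)M_l(y_t)\qquad(\alpha\in\mathcal A).$$
By Cramer's rule, $W\varphi(t)M_1(y_t)$ is a combination of these $\dd^\alpha f_t$ with polynomial coefficients. Since $M_1=Y_1^m$ and $y_t(t)=e_1$, the series $M_1(y_t)$ is a unit. The inequality follows.
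\end{proof}

\noindent\textit{Proof of Theorem \ref{scale}.}
We use the following theorem of Waldschmidt and Skoda \cite[\S7.5]{Wa}, which is obvious for $s=1$. If a nonzero polynomial of degree $L$ vanishes to order at least $\tau\geq1$ at every point of a finite subset of $\CC^s$, then that subset lies on a hypersurface of degree at most $sL/\tau$.

By Propositions \ref{vanishing} and \ref{wronskian}, $W$ vanishes to order at least $T-m^sN$ at the points of $Z_X$ where $\varphi\neq0$. These points lie, therefore, on a hypersurface of degree at most
$$\frac{s\,(skm^sN+O(1))}{T-m^sN}=\frac38\,sc\,m^{s+1}N+o(1)\qquad(X\to\infty).$$
Add the hypersurface $\varphi=0$ and use $N\leq(m+1)^{\rho-1}$. For large $X$, the set $Z_X$ then lies on a hypersurface of degree at most $2sc(m+1)^{s+\rho}$. By linear algebra we can take it to be defined over $K$. Finally, $m+1$ is bounded by a constant multiple of $h^s\eta^{-s-1}$.\hfill$\Box$

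\vspace{.3cm}

\noindent\textit{Proof of Theorem \ref{main}.}
Assume first that $B$ is open in $\AA^s$. Put $h=\log H$, and let $Z$ be the finite set of points in the statement. Only finitely many pairs $(i,a)$ give a nontrivial condition; let $g\geq1$ bound their number. Put $\eta=\eps/(5g)$, and let $L$ be the largest of the degree bounds of Theorem \ref{scale} for those pairs.

We claim that every nonempty subset $Z'\subset Z$ has at least $\eta|Z'|$ points on some hypersurface of degree at most $L$. Suppose not. Then, for every pair and every large $X$, fewer than $\eta|Z'|$ points of $Z'$ have $\theta_t(X)\geq\eta$. Since $\theta_t(X)\leq2$, this gives
$$\sum_{t\in Z'}\theta_t(X)\leq3\eta|Z'|.$$
Let $J(t)$ be the set of jump primes of $t$. Take $X=2^j$, and sum over $j$ and over the pairs. As $\sigma\to1^+$,
$$\sum_{t\in Z'}\sum_{\pp\in J(t)}\Nm\pp^{-\sigma}\leq3g\eta|Z'|\sum_{j\geq1}\frac{2^{j(1-\sigma)}}{j\log2}+O(1)=\frac{3\eps|Z'|}{5\log2}\log\frac1{\sigma-1}+O(1).$$
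As $3<5\log2$, this contradicts the fact that every $J(t)$ has lower density greater than $\eps$. The claim is proved.

Apply the claim to $Z$, remove the points on the resulting hypersurface, and repeat. After at most $1+\eta^{-1}\log|Z|$ steps no point is left. The number of points of $K^s$ of height at most $H$ is $H^{O(1)}$, so $\log|Z|=O(h)$. The union of the hypersurfaces has degree $O(\eta^{-1}hL)$, which is of the required form.

When $s=1$, the claim applied to $Z$ gives directly $|Z|\leq L/\eta$. If we only count the jump primes of one pair $(i,a)$, the same argument yields
\begin{equation}\label{curve}
|Z|\leq C\eps^{-2\rho-3}(\log H)^{\rho+1}.
\end{equation}

Now let $B$ be arbitrary, of dimension $s$. After shrinking it, there is a finite \'etale morphism $\pi$ from $B$ onto an open subset of $\AA^s$, with $h(\pi(t))=O(h(t)+1)$. We have not assumed that the fibres are connected, so the previous case applies to $\pi\circ f$. Its geometric generic fibre modulo a large prime is a disjoint union of conjugates of that of $f$. Moreover, $\cX_t$ is a union of components of its fibre over $\pi(t)$. Hence almost every jump prime of $t$ is a jump prime of $\pi(t)$. It only remains to pull back by $\pi$ the hypersurface obtained in $\AA^s$.\hfill$\Box$

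\vspace{.3cm}

Suppose that the generic fibre is ordinary modulo the primes of a set of density $\delta_0$, and that the jump primes of $t$ have lower density at most $\eps$. Then $\cX_t$ is ordinary at a set of primes of upper density at least $\delta_0-\eps$. The same holds for $(i,a)$-ordinarity. This is how we obtain the remaining statements.

\vspace{.3cm}

\noindent\textit{Proof of Corollary \ref{hundred}.}
A nonzero polynomial of degree $L$ has at most $L(2H+1)^{s-1}$ zeros in $\ZZ^s\cap[-H,H]^s$, so the first assertion follows from Theorem \ref{main}. The generic complete intersection is ordinary in every characteristic \cite{IlOrd}. So is the generic hyperelliptic curve in every odd characteristic \cite{GP}, and a curve is ordinary if and only if its Jacobian is.\hfill$\Box$

\vspace{.3cm}

\noindent\textit{Proof of Theorem \ref{dwork}.}
Let $B\subset\AA^1$ be the locus of smooth fibres, which contains the Fermat point $\lambda=0$. If $p\equiv1\bmod d$, the Fermat hypersurface over $\FF_p$ is ordinary. Indeed, each character of $\mu_d^{n+1}$ occurs at most once in $H^i_{\rm dR}$, and the Cartier isomorphism $F^a/F^{a+1}\cong G_a/G_{a-1}$ is $\FF_p$-linear and equivariant. So $F^a$ and $G_{a-1}$ involve complementary sets of characters. Ordinarity is an open condition, hence the generic fibre is ordinary modulo almost every prime of $K$ that splits completely in $K(\mu_d)$. Point i follows from Theorem \ref{main}, applied with $\eps/[K(\mu_d):K]$.

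For point ii take $(i,a)=(n-1,1)$. Frobenius acts on the line $H^{n-1}(\cO)$ through the coefficient of $(x_0\cdots x_n)^{p-1}$ in the $(p-1)$-th power of the equation. This coefficient is a polynomial in $\lambda$ with leading term $(-\lambda)^{p-1}$. So the generic fibre is $(n-1,1)$-ordinary for almost all primes, and by (\ref{curve}) it suffices to prove that $\rho\leq n$.

Here $F^1\cH$ has corank one. Poincar\'e duality identifies $E$ with $\cH\otimes\det\cH$, and the line of $e_1$ with $F^{n-1}\cH\otimes\det\cH$. Thus $\rho$ is the rank of the submodule of $\cH$ generated by the holomorphic $(n-1)$-form, and this submodule is irreducible by Proposition \ref{irr}. The form is invariant under the diagonal automorphisms $(\zeta_0,\ldots,\zeta_n)\in\mu_{n+1}^{n+1}$ with $\prod\zeta_j=1$. By \cite[Thm. 1.4]{CD} (see also \cite{KaAnother}), the nonconstant part of the invariant cohomology is the inverse image of a hypergeometric $\cD$-module of rank $n$. Hence $\rho\leq n$.\hfill$\Box$

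\begin{nota}
The uniformity in $\eps$ and $H$ has some further consequences. In Corollary \ref{hundred} we may take $\eps=H^{-c_2}$ for a small $c_2>0$, with only $O(H^{s-1/2})$ exceptions. For the classical Dwork family over $\QQ$, every interval $[H,H+C_\eps(\log H)^{n+1}]$ contains an integer whose fibre has a unit root at a set of primes of upper density at least $1-\eps$.

Exceptions do occur: the Hasse invariant of the Fermat fibre is nonzero only for $p\equiv1\bmod n+1$. Our argument bounds the number of exceptional fibres but does not identify them, so it does not prove the conjectures for a fibre given in advance. Nor does it give a positive lower density of ordinary primes, because the hypersurface of Theorem \ref{scale} may change with $X$.
\end{nota}

\end{document}
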